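\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\sX}{\mathsf X}
\newcommand{\sY}{\mathsf Y}
\newcommand{\sU}{\mathsf U}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\gr}{\operatorname{gr}}
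\newcommand{\lQI}{\lambda_{\mathrm{QI}}}
\newcommand{\lalg}{\lambda_{\mathrm{alg}}}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title[Lie isomorphisms and sharp multiplicative gaps]{Lie isomorphisms and sharp multiplicative gaps for quasi-isometries of nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We exhibit a five-dimensional nilpotent lattice with word metrics $d_1,d_2,\ldots$, all with isometric asymptotic cones, such that the infimum of the multiplicative constants of quasi-isometries from $d_1$ to $d_k$ is exactly $k^{1/3}$. No multiplicative gap exists in smaller dimension.

The computation rests on a lifting theorem: every first-layer Pansu differential of a quasi-isometry onto a filiform group is induced by an isomorphism of Lie groups. In particular, quasi-isometric filiform Lie groups are isomorphic. We prove a similar theorem for groups whose cones satisfy a rank condition, when the blow-downs are affine. In both classes, and hence for all two-generator metabelian groups, a lattice has a multiplicative gap if and only if its Malcev completion is not Carnot.
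\end{abstract}

\maketitle

\section{Introduction}

Two word metrics on a nilpotent group can have isometric asymptotic cones and still be far apart. For finitely generated torsion-free nilpotent groups with word metrics $(N,d_S)$ and $(M,d_T)$, let $\lQI(d_S,d_T)$ be the infimum of those $\Lambda$ for which there is a $(\Lambda,A)$-quasi-isometry $N\to M$ for some $A$. A group has a \emph{multiplicative gap} if it carries two word metrics with isometric cones and $\lQI>1$. Mukherjee, Samanta and Thandar \cite{MST} found the first nilpotent example. It has dimension seven, and its lower bound $1+\varepsilon$ comes from a compactness argument. We show that gaps first appear in dimension five, that they are already unbounded there, and that in many groups $\lQI$ can be computed exactly.

We begin with the quantity that computes it. Let $G,H$ be simply connected nilpotent Lie groups, with Lie algebras $\fg,\fh$ and abelianizations $\pi:G\to V_G$, $\pi:H\to V_H$. Let $\mathscr L(G,H)$ be the set of linear maps $V_G\to V_H$ induced by Lie isomorphisms $G\to H$. When $G,H$ are the Malcev completions of $N,M$, give $V_G,V_H$ the limit norms $\ell_S,\ell_T$, whose unit balls are the convex hulls of $\pi(S),\pi(T)$, and put
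$$
 \lalg(d_S,d_T):=\inf_{L\in\mathscr L(G,H)}\max\{\|L\|,\|L^{-1}\|\}.
$$
One always has $\lQI\le\lalg$. For the reverse inequality one must produce a Lie isomorphism from a quasi-isometry $\Psi$. As in \cite{MST}, let $\mathscr D_1(\Psi)$ be the set of first-layer Pansu differentials of the fixed-basepoint blow-downs of $\Psi$. Recall that a group of step $s$ is \emph{filiform} if its dimension is $s+1$.

\begin{mainthm}\label{thm:A}
Let $\Psi:G\to H$ be a quasi-isometry of simply connected nilpotent Lie groups, with $H$ filiform. Then $\mathscr D_1(\Psi)\subseteq\mathscr L(G,H)$. In particular, $G$ and $H$ are isomorphic.
\end{mainthm}

The second class is defined by a rank condition. Let $\fh^j$ be the lower central series and $\gr\fh=V_1\oplus\cdots\oplus V_s$ the associated graded algebra. We say that $H$ satisfies \emph{condition} (R) if, for some $k\ge1$,
\begin{equation}\tag{R}
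 \fh^{k+1}\text{ is abelian},\qquad
 \operatorname{rank}\ad v\ge2\quad\text{for all }0\ne v\in V_j\otimes\CC,\ j\le k.
\end{equation}
The rank is taken in $\gr\fh\otimes\CC$. For $j=1$ the inequality characterizes rigidity of the cone in the sense of Tanaka \cite{DR,OW}. Thus (R) holds for every metabelian group with a rigid cone.

\begin{mainthm}\label{thm:B}
Suppose that $H$ satisfies \textup{(R)}, and let $\Psi:G\to H$ be a quasi-isometry all of whose pointed blow-downs are affine. Then $\mathscr D_1(\Psi)=\{L\}$ for some $L\in\mathscr L(G,H)$, and
\begin{equation}\label{eq:defect}
 \|\pi\Psi(x)-L\pi(x)\|\le C_\varepsilon(1+|x|)^\varepsilon
 \qquad(x\in G,\ \varepsilon>0).
\end{equation}
The hypothesis on blow-downs is automatic if the graded automorphisms of $\gr\fh$ are all diagonal in one basis of $V_1$.
\end{mainthm}

These two results determine when gaps occur. A group is \emph{Carnot} if $\fh\cong\gr\fh$.

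\begin{mainthm}\label{thm:C}
Let $(N,d_S)$ and $(M,d_T)$ be as above, and let $H$ be the Malcev completion of $M$.
\begin{enumerate}
\item If $H$ is filiform, or if $H$ satisfies \textup{(R)} and every bi-Lipschitz homeomorphism of its cone is affine, then $\lQI(d_S,d_T)=\lalg(d_S,d_T)$.
\item If $H$ satisfies \textup{(R)}, then $\lQI(d_S,d_T)=1$ if and only if $\lalg(d_S,d_T)=1$.
\item If $H$ is filiform, or satisfies \textup{(R)}, or is metabelian with $\dim V_H\le2$, then $M$ has a multiplicative gap if and only if $H$ is not Carnot.
\end{enumerate}
\end{mainthm}

For a finite symmetric generating set $S$, let $S_k$ be the ball of radius $k$ for $d_S$.

\begin{mainthm}\label{thm:D}
There is a five-dimensional torsion-free nilpotent group with a finite symmetric generating set $S$ such that the metrics $d_{S_k}$ have isometric asymptotic cones and
$$
 \lQI(d_S,d_{S_k})=k^{1/3}\qquad(k\ge1).
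$$
No finitely generated torsion-free nilpotent group of dimension at most four has a multiplicative gap.
\end{mainthm}

The closest earlier result is \cite[Theorem 3]{MST}, which extends the duals of extreme first-layer maps to isomorphisms of cohomology rings. For the groups above we obtain isomorphisms of the Lie algebras themselves. Burago \cite{Bur} has applied the cohomological statement to bi-Lipschitz equivalence of lattices. Word metrics with isometric cones and no $(1,A)$-quasi-isometry go back to Breuillard--Le Donne \cite{BLD}.

Theorems \ref{thm:A} and \ref{thm:B} establish cases of the conjecture that quasi-isometric simply connected nilpotent Lie groups are isomorphic \cite[Conjecture 19.114]{Cor18}. Earlier progress came from invariants: the graded algebra \cite{Pan89}, Betti numbers \cite{Sha}, the cohomology ring \cite{Sau,GK,AY}, and Dehn functions \cite{LPT,GLP}. The preprint \cite{Das} announces the conjecture as a consequence of the assertion that integrable measure equivalence determines the Malcev completion. That assertion conflicts with \cite{DLT}, where nilpotent groups with isomorphic graded algebras are shown to be integrably measure equivalent, and we regard the conjecture as open. The identity $\lQI=\lalg$ for all nilpotent groups would imply it for groups with lattices. We prove neither that identity nor Theorem \ref{thm:C}(3) in full generality.

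To construct an isomorphism, we make the Maurer--Cartan form of $\Psi$ constant modulo smaller and smaller ideals, using corrections of subpolynomial size. If a correction were too large, a blow-down of it would violate a Liouville theorem for a linear system on a free nilpotent group. Once the ideal is abelian, the Maurer--Cartan equation is affine and can be averaged. The compactness scheme is modeled on those of Avellaneda--Lin \cite{AL} and Simon \cite{Sim}, and averages of pulled-back forms appear in \cite{AY}. In the filiform case we also use Xie's description \cite{Xie} of the bi-Lipschitz maps of the model cone.

\emph{Organization.} Sections \ref{sec:prelim} and \ref{sec:straight} contain the notation and the averaging argument. Section \ref{sec:lin} proves the straightening step. Sections \ref{sec:rigid} and \ref{sec:fil} apply it to rigid cones and to filiform groups, and Section \ref{sec:gap} computes the gaps. Three auxiliary lemmas are proved in Appendix \ref{app}.

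\section{Preliminaries}\label{sec:prelim}

The groups $G,H$ carry left-invariant Riemannian metrics, and $\Psi:G\to H$ is a quasi-isometry. We write $|x|=d(e,x)$ and $\jb x=1+|x|$. Elements of a Lie algebra act on functions as left-invariant vector fields. A quasi-isometry of lattices is extended to the Malcev completions by nearest points.

\subsection{Cones and blow-downs}
Choose complements $W_j$ of $\fg^{j+1}$ in $\fg^j$. By \cite{Gui},
\begin{equation}\label{eq:guiv}
 \jb{\exp(Z_1+\cdots+Z_s)}\asymp1+\textstyle\sum_j\|Z_j\|^{1/j}\qquad(Z_j\in W_j).
\end{equation}
Let $\sigma_r:G\to G_\infty$ be the map to the Carnot group of $\gr\fg$ that divides $Z_j$ by $r^j$. The group laws transported by $\sigma_r$ are polynomial and converge to that of $G_\infty$. A \emph{pointed blow-down} of $\Psi$ along $(c_n,R_n)$, where $R_n\to\infty$, is a locally uniform limit $\Psi_\infty$ of the maps
$$
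 \sigma_{R_n}(x)\longmapsto\sigma_{R_n}\bigl(\Psi(c_n)^{-1}\Psi(c_nx)\bigr).
$$
It has \emph{fixed basepoint} if $c_n=e$.

We use the following consequences of \cite{Pan83,Pan89}; see \cite[Lemmas 4.1, 4.3, 4.7 and Section 5]{MST}. Every sequence $(c_n,R_n)$ has a subsequence along which a blow-down exists. The blow-down is a bi-Lipschitz homeomorphism, Pansu differentiable almost everywhere, and its differentials are graded isomorphisms. In particular $G$ and $H$ have the same dimension and the same step $s$. For a $(\Lambda,A)$-quasi-isometry of word metrics, $\Psi_\infty$ is $\Lambda$-bi-Lipschitz for the sub-Finsler metrics defined by $\ell_S,\ell_T$, and its first-layer differentials satisfy $\|L^{\pm1}\|\le\Lambda$. A bi-Lipschitz homeomorphism $\Phi$ of Carnot groups is \emph{affine} if it is a graded isomorphism followed by a left translation. This holds as soon as $\pi\Phi$ is a constant plus a homomorphism.

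Let $K=\exp\fk$, where $\fg^2\subseteq\fk\subseteq\fg$. Pulling back one bump function by $\sigma_R$ gives smooth probability densities $\phi_R$ on $K$, for $R\ge1$, with
\begin{equation}\label{eq:density}
 \operatorname{supp}\phi_R\subseteq\{|z|\le CR\},\qquad
 \|Z\phi_R\|_{L^1(K)}\le C\|Z\|R^{-j}\quad(Z\in\fk\cap\fg^j).
\end{equation}

\subsection{Maurer--Cartan forms}
For a smooth map $F:G\to H$, regard $\omega=F^{-1}dF$ as a function $G\to\operatorname{Hom}_\RR(\fg,\fh)$. It satisfies
\begin{equation}\label{eq:MC}
 X\omega(Y)-Y\omega(X)=\omega([X,Y])-[\omega(X),\omega(Y)]\qquad(X,Y\in\fg).
\end{equation}
For smooth $\vartheta:G\to\fh$, the form of $F\exp(-\vartheta)$ is
\begin{equation}\label{eq:gauge}
 e^{\ad\vartheta}\omega-\frac{e^{\ad\vartheta}-1}{\ad\vartheta}\,d\vartheta .
\end{equation}

\begin{lemma}[Smoothing]\label{lem:smooth}
The map $\Psi$ is at bounded distance from a smooth map $F$ with bounded $\omega$.
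\end{lemma}

A function $\varphi$ on $G$ has \emph{mean $\mu$ along $X$ at $(c_n,R_n)$} if, for each $C$,
$$
 \frac1{R_n}\int_0^{tR_n}\varphi(c_nze^{\tau X})\,d\tau\longrightarrow t\mu
 \quad\text{uniformly for }|z|\le CR_n,\ |t|\le C.
$$
Let $F$ be as in Lemma \ref{lem:smooth}. Since $\pi\omega=d(\pi F)$, we have the following principle. If a coordinate of $\pi\Psi_\infty$ has constant derivative $\mu$ in the direction $\pi X$, then that coordinate of $\pi\omega(X)$ has mean $\mu$ along $X$ at the sequence defining $\Psi_\infty$.

\subsection{Free nilpotent groups with weights}
Let $\FF$ be the free nilpotent Lie group of step $s$ whose Lie algebra $\ff$ has generators $\sX_1,\ldots,\sX_d$. Positive integer weights $w_i$ define dilations by $\delta_r\sX_i=r^{w_i}\sX_i$. Fix a left-invariant homogeneous distance \cite{HS}, with closed balls $B(x,r)$. Chow's theorem and homogeneity give a constant $C$ such that
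\begin{equation}\label{eq:chow}
 \text{each $z\in\FF$ is a product of at most $C$ factors $e^{t\sX_i}$ with $|t|\le C|z|^{w_i}$.}
\end{equation}

Let $E=E_0\oplus\cdots\oplus E_q$ be a finite-dimensional graded real vector space, and let $T_i:E\to E$ be linear of degree $w_i$. We call $(T_i)$ \emph{of finite type} if, for each nonzero $\nu\in\CC^d$, the equations
\begin{equation}\label{eq:symbol}
 \nu_iv_{j+w_i}+T_iv_j=0\qquad(1\le i\le d,\ 0\le j\le q-w_i)
\end{equation}
have no nonzero solution $v\in E\otimes\CC$. The next lemma is a weighted relative of the criterion in \cite{DR,OW}.

\begin{lemma}[Polynomial solutions]\label{lem:poly}
If $(T_i)$ is of finite type, then every continuous $\xi:\FF\to E$ with
$$
 \sX_i\xi_{j+w_i}+T_i\xi_j=0\qquad(1\le i\le d,\ 0\le j\le q-w_i)
$$
in the sense of distributions is a polynomial in exponential coordinates.
\end{lemma}

We also need a form of the Mautner phenomenon.

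\begin{lemma}[Invariant directions]\label{lem:mautner}
Let $f$ be a function on a simply connected nilpotent Lie group, uniformly continuous for a left-invariant metric. The vectors $Z$ with $Zf=0$ form an ideal.
\end{lemma}

\section{Straight maps and averaging}\label{sec:straight}

\begin{definition}[Slow functions and straight maps]
A vector-valued function is \emph{slow} if it is $O(\jb x^\varepsilon)$ for every $\varepsilon>0$. A smooth map $F:G\to H$ is \emph{straight modulo} an ideal $\fa\subseteq\fh$ if $\omega$ is slow and is constant modulo $\fa$.
\end{definition}

By \eqref{eq:MC}, the constant is a Lie homomorphism $\fg\to\fh/\fa$. A straight map need not be a quasi-isometry.

\begin{lemma}[Averaging]\label{lem:average}
Let $F$ be straight modulo $\fa$, and let $\fb$ be an ideal of $\fh$ with $[\fa,\fa]\subseteq\fb\subseteq\fa$. Then $\omega\bmod\fa$ lifts to a homomorphism $A:\fg\to\fh/\fb$. If $[\fh,\fa]\subseteq\fb$, then $\omega\equiv A+df\pmod\fb$ for a smooth $f:G\to\fa/\fb$ with slow differential.
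\end{lemma}

\begin{proof}
We may assume $\fb=0$. The linear lifts $A:\fg\to\fh$ of $\omega\bmod\fa$ form a finite-dimensional affine space. Since $\fa$ is abelian, the map
$$
 \mathcal C(A)(X,Y):=A[X,Y]-[AX,AY]
$$
is affine on this space, and so has closed image. Put $A_R=\int_G\phi_R\,\omega$. Integrating \eqref{eq:MC} by parts and using \eqref{eq:density} gives
$$
 \mathcal C(A_R)=\int_G\phi_R\,\mathcal C(\omega)=O(R^{-1/2}).
$$
Hence $\mathcal C$ has a zero $A$. If $\fa$ is central, then \eqref{eq:MC} says that $\omega-A$ is closed, and therefore exact.
\end{proof}

\begin{lemma}[The terminal step]\label{lem:terminal}
Let $F$ be straight modulo $\fa\subseteq\fh^2$, with $\pi F-\pi\Psi$ slow, and let $L:V_G\to V_H$ be induced by $\omega$. Then \eqref{eq:defect} holds, $\mathscr D_1(\Psi)=\{L\}$, and $L$ is invertible. If $\fa$ is abelian, then $L\in\mathscr L(G,H)$.
\end{lemma}

\begin{proof}
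The function $\pi F-L\pi$ is constant, which gives \eqref{eq:defect}. Every fixed-basepoint blow-down thus satisfies $\pi\Psi_\infty=L\pi$. This proves the next two assertions. If $\fa$ is abelian, Lemma \ref{lem:average} gives a homomorphism $\fg\to\fh$ inducing $L$. It is onto because $L$ is onto and $\fh$ is nilpotent, and the two algebras have equal dimension.
\end{proof}

\section{Linearized blow-downs and the straightening step}\label{sec:lin}

Let $F$ be straight modulo $\fa$, and let $X_1,\ldots,X_d$ generate $\fg$, with redundancy allowed. Write $\omega(X_i)=Q_i+\eta_i$, where $Q_i\in\fh$ is constant and $\eta_i:G\to\fa$ is slow. Suppose that we are given ideals $\fa=\fa_0\supseteq\cdots\supseteq\fa_{q+1}=0$ of $\fh$ and integers $1\le w_i\le\kappa$ with
\begin{equation}\label{eq:filtration}
 [\fh,\fa_j]\subseteq\fa_{j+1},\qquad
 [Q_i,\fa_j]\subseteq\fa_{j+w_i},\qquad
 [\fa_j,\fa_k]\subseteq\fa_{j+k+\kappa},
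\end{equation}
where $\fa_j=0$ for $j>q$. Choose complements $E_j$ of $\fa_{j+1}$ in $\fa_j$, and let $\eta_{i,j}$ be the $E_j$-component of $\eta_i$. Call $i$ \emph{critical} if $w_i=\kappa$.

\begin{proposition}[Straightening]\label{prop:straighten}
Assume the following.
\begin{enumerate}
\item[(i)] Either $\dim E_0=1$, or $\eta_{i,0}$ is bounded for each critical $i$.
\item[(ii)] Whenever $R_n\to\infty$ and $\jb{c_n}\le R_n^{O(1)}$, there are a subsequence and vectors $\mu_i\in E_0$, zero for noncritical $i$, with two properties. For critical $i$, the function $\eta_{i,0}$ has mean $\mu_i$ along $X_i$ at $(c_n,R_n)$. The degree-$w_i$ parts $T_i$ of $\ad(Q_i+\mu_i)|_{\fa}$ form a family of finite type.
\end{enumerate}
Then $F\exp(-\vartheta)$ is straight modulo $\fa_1$ for some slow smooth $\vartheta:G\to E_0$.
\end{proposition}

Let $p:\FF\to G$ send $\sX_i$ to $X_i$, and pull functions back by $p$. The size of $p(z)$ is polynomially bounded in that of $z$, and each point of $G$ has a lift of polynomially bounded size. So a function on $G$ is slow exactly when its pullback is slow.

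Define the \emph{excess}
\begin{equation}\label{eq:excess}
 \Omega(x,r):=\inf_{\lambda}\ \max_{i,\ j<w_i}\
 \sup_{\substack{y\in B(x,r)\\|t|\le r^{w_i}}}
 r^{-j}\Bigl\|\int_0^t\bigl(\eta_{i,j}(ye^{\tau\sX_i})-\lambda_{i,j}\bigr)\,d\tau\Bigr\|,
\end{equation}
where the infimum is over constants $\lambda_{i,j}\in E_j$.

\begin{lemma}[Selection of scales]\label{lem:select}
Either $\Omega(e,r)=O(r^\varepsilon)$ as $r\to\infty$ for every $\varepsilon>0$, or there are $\beta>0$, $r_n\to\infty$ and $x_n\in\FF$ such that $\jb{x_n}\le r_n^{O(1)}$, $h_n:=\Omega(x_n,r_n)\ge r_n^\beta$, and
\begin{equation}\label{eq:growth}
 \Omega(x_n\delta_{r_n}y,\rho r_n)\le2h_n(1+|y|+\rho)^{1/4}\max\{\rho^\beta,\rho^{\beta+1/4}\}
 \qquad(y\in\FF,\ \rho\ge1/r_n).
\end{equation}
\end{lemma}

\begin{proof}
Call $\gamma\ge0$ admissible if $\Omega(x,r)\le C_\varepsilon(\jb x+r)^\varepsilon r^\gamma$ for all $\varepsilon>0$, $x\in\FF$ and $r\ge1$. By slowness, $\kappa$ is admissible. The infimum $\beta_0$ of the admissible exponents is admissible too. If $\beta_0=0$, the first alternative holds.

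Otherwise choose $\beta>0$ with $\beta_0-\frac14<\beta<\beta_0$, and $\varepsilon\le\frac14$ for which the bound with exponent $\beta$ fails. The numbers
$$
 K_n:=\sup_{x,\ r\ge1}\frac{\Omega(x,r)}{(\jb x+r)^\varepsilon(r^\beta+r^{\beta_0}/n)}
$$
are finite and tend to infinity. Choose $(x_n,r_n)$ at which the ratio is at least $K_n/2$. This gives \eqref{eq:growth}, and $h_n\ge r_n^\beta$ for large $n$. Admissibility of $\beta_0$, used with $\varepsilon/2$, gives $K_n\jb{x_n}^{\varepsilon/2}\le Cr_n^{1/4}$. The remaining assertions follow.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:straighten}]
In Steps 1--4 we exclude the second alternative of Lemma \ref{lem:select}. Suppose that it holds. Apply (ii) with $c_n=p(x_n)$ and $R_n=r_n^\kappa$, noting that $|p(z)|=O(R_n)$ when $|z|=O(r_n)$. On the balls $B(x_n,Cr_n)$, slow functions are at most $r_n^{o(1)}$. In \eqref{eq:excess}, the pairs with $w_i-j<\kappa$ therefore contribute at most $r_n^{\kappa-1+o(1)}$. The other pairs contribute $o(r_n^\kappa)$ by (ii). Hence
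\begin{equation}\label{eq:small}
 h_nr_n^{-\kappa}\longrightarrow0.
\end{equation}

\emph{Step 1: line integrals.} For $j<w_i$, let $\lambda^n_{i,j}$ be the average of $\eta_{i,j}(x_ne^{\tau\sX_i})$ over $0\le\tau\le r_n^{w_i}$. It is at most $r_n^{o(1)}$ in norm, and $\lambda^n_{i,0}\to\mu_i$ for critical $i$. Put
$$
 I^n_{i,j}(y,t):=\frac1{h_nr_n^j}\int_0^{tr_n^{w_i}}
 \bigl(\eta_{i,j}(x_n\delta_{r_n}(y)e^{\tau\sX_i})-\lambda^n_{i,j}\bigr)\,d\tau .
$$
Let $(y,\rho)$ range over a bounded set, with $\rho\ge1/r_n$. By \eqref{eq:growth}, $I^n_{i,j}$ is within $C\rho^{j+\beta}$ of a linear function $t\,m(y,\rho)$ on $B(y,\rho)\times[-\rho^{w_i},\rho^{w_i}]$. The slopes belonging to nested balls of comparable radii differ by at most $C\rho^{j+\beta-w_i}$. The slope $m(e,1)$ is bounded, because $I^n_{i,j}(e,1)=0$. Summing over dyadic radii gives $\|m(y,\rho)\|\le C\rho^{\gamma-w_i}$, where $\gamma=\min\{\beta,\frac12\}$. Thus, on bounded sets,
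\begin{equation}\label{eq:holder}
 \|I^n_{i,j}(y,t)\|\le C\max\{|t|^{1/w_i},1/r_n\}^\gamma .
\end{equation}

\emph{Step 2: the equation for the displacement.} Put
$$
 Q_i^n:=Q_i+\sum_{j<w_i}\lambda^n_{i,j},\qquad
 \eta_i^n(z):=\eta_i(x_nz)-\sum_{j<w_i}\lambda^n_{i,j}.
$$
Since $\FF$ is free, there is a homomorphism $A_n:\FF\to H$ sending $\sX_i$ to $Q_i^n$. Modulo $\exp\fa$, it has the same derivatives along the generators as $z\mapsto F(px_n)^{-1}F(p(x_nz))$. We may therefore write
$$
 F(px_n)^{-1}F(p(x_nz))=A_n(z)\exp(\zeta'(z))\exp(\zeta_0(z)),
 \qquad \zeta'\in\fa_1,\quad\zeta_0\in E_0.
$$
Set $\zeta=\zeta_0+\zeta'$, so that $\zeta(e)=0$. The Maurer--Cartan form of $A_n\exp\zeta'$ takes the value $Q_i^n+\eta_i'$ on $\sX_i$, where $\eta_i'\in\fa_1$. Computing it in two ways by \eqref{eq:gauge} gives $\sX_i\zeta_0=\eta^n_{i,0}$ and
$$
 Q_i^n+\eta_i'=e^{\ad\zeta_0}(Q_i^n+\eta_i^n)-\frac{e^{\ad\zeta_0}-1}{\ad\zeta_0}\eta^n_{i,0},
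 \qquad
 \sX_i\zeta'+[Q_i^n,\zeta']=\frac{\ad\zeta'}{1-e^{-\ad\zeta'}}\eta_i'.
$$
All these series terminate. Expanding them, we obtain
\begin{equation}\label{eq:displacement}
 \sX_i\zeta+[Q_i^n,\zeta]=\eta_i^n+\tfrac12[\zeta_0,\eta^n_{i,0}]+\mathcal R_i.
\end{equation}
Here $\mathcal R_i$ is a fixed finite linear combination of terms obtained by applying a nonempty word in $\ad\zeta_0,\ad\zeta'$ to one of
\begin{equation}\label{eq:seeds}
 [\zeta_0,Q_i^n],\qquad[\zeta_0,\eta^n_{i,0}],\qquad\eta_i^n-\eta^n_{i,0}.
\end{equation}

\emph{Step 3: passage to the limit.} Put $\xi^n_j(y):=\zeta_j(\delta_{r_n}y)/(h_nr_n^j)$. We show by induction on $j$ that a subsequence of $\xi_j^n$ converges locally uniformly.

If $j<w_i$, no bracket in \eqref{eq:displacement} has an $E_j$-component. Hence
\begin{equation}\label{eq:increments}
 \xi_j^n(ye^{t\sX_i})-\xi_j^n(y)=I^n_{i,j}(y,t).
\end{equation}
If $j\ge w_i$, multiply the $E_j$-component of \eqref{eq:displacement} by $r_n^{w_i-j}/h_n$. The first term becomes $\sX_i\xi^n_j$, and the term $\eta^n_{i,j}$ becomes $O(r_n^{-\beta+o(1)})$. The brackets involve only $\zeta_0,\ldots,\zeta_{j-1}$, so we discard the other components of $\zeta$ when estimating them. For the norm $\|v\|_n:=\max_kr_n^{-k}\|v_k\|$ on $\fa$, the induction hypothesis and \eqref{eq:filtration} give
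$$
 \|\zeta\|_n=O(h_n),\qquad\|[v,v']\|_n\le Cr_n^{-\kappa}\|v\|_n\|v'\|_n .
$$
Also $\|Q_i^n-Q_i-\mu_i\|_n=o(r_n^{\kappa-w_i})$. Thus $[Q_i^n,\zeta]$ contributes $T_i\xi^n_{j-w_i}+o(1)$.

The first two expressions in \eqref{eq:seeds} have norm $O(h_nr_n^{-w_i})$; for the second we use (i). The third has norm at most $r_n^{-1+o(1)}$. Each operator $\ad\zeta_0$ or $\ad\zeta'$ contributes a factor $O(h_nr_n^{-\kappa})$. By \eqref{eq:small}, $\|\mathcal R_i\|_n=o(h_nr_n^{-w_i})$, so $\mathcal R_i$ contributes $o(1)$.

The term $\frac12[\zeta_0,\eta^n_{i,0}]$ contributes $o(1)$ if $i$ is not critical, and it vanishes if $\dim E_0=1$. In the remaining case its contribution is bilinear in $\xi^n_0$ and $\eta^n_{i,0}\circ\delta_{r_n}$, with bounded coefficients. The first factor converges locally uniformly. The second is bounded by (i), and tends weakly to zero on each $\sX_i$-line by (ii). So this contribution is locally bounded and tends weakly to zero on these lines.

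It follows that $\sX_i\xi^n_j$ is locally bounded when $j\ge w_i$. Together with \eqref{eq:chow}, \eqref{eq:holder} and \eqref{eq:increments}, this shows that the $\xi^n_j$ are locally bounded and asymptotically equicontinuous. The Arzel\`a--Ascoli theorem completes the induction. The limit $\xi$ satisfies $\sX_i\xi_{j+w_i}+T_i\xi_j=0$ for $0\le j\le q-w_i$, and is a polynomial by Lemma \ref{lem:poly}.

\emph{Step 4: the Liouville argument.} We claim that $P:=\sX_i\xi_j$ is constant for $j<w_i$. If $w_i-j<\beta$, then $\|I^n_{i,j}\|\le r_n^{w_i-j-\beta+o(1)}\to0$ on bounded sets, so $P=0$.

Suppose that $w_i-j\ge\beta$. For each $\rho\ge1$, the limit of \eqref{eq:growth} at $y=e$ gives a vector $m_\rho$ with
$$
 \Bigl\|\int_0^t\bigl(P(\delta_\rho(ye^{\tau\sX_i}))-m_\rho\bigr)\,d\tau\Bigr\|
 \le C\rho^{j-w_i+\beta+1/2}\le C\rho^{1/2}\qquad(|y|,|t|\le1).
$$
If $P$ had weighted degree $D\ge1$, we could divide by $\rho^D$ and let $\rho\to\infty$. The top homogeneous part of $P$ would then be constant on $B(e,1)$, which is impossible. This proves the claim.

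Each $I^n_{i,j}$ therefore converges locally uniformly to a linear function of $t$ that does not depend on $y$. By \eqref{eq:excess}, $\Omega(x_n,r_n)=o(h_n)$. This contradicts the definition of $h_n$.

\emph{Step 5: the correction.} We now know that $\Omega(e,r)=O(r^\varepsilon)$ for all $\varepsilon>0$. Almost optimal constants $\lambda_{i,0}$ at the radii $r$ and $2r$ differ by $O(r^{\varepsilon-w_i})$. Along dyadic radii they converge at this rate to vectors $\lambda_i$.

By Lemma \ref{lem:average}, $\omega\equiv A+df\pmod{\fa_1}$ with $f:G\to E_0$, and $X_if-\eta_{i,0}$ is constant. Let $\chi:\FF\to E_0$ be the homomorphism with $\sX_i(f\circ p-\chi)=\eta_{i,0}-\lambda_i$. By \eqref{eq:chow}, $f\circ p-\chi$ is slow. On each one-parameter subgroup of $\ker p$, the function $\chi$ is then both linear and slow, hence zero. So $\chi$ descends to $G$. The function $\vartheta=f-\chi$ and its differential are slow. The form \eqref{eq:gauge} is thus slow, and it equals $A+d\chi$ modulo $\fa_1$.
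\end{proof}

\section{Rigid cones and affine blow-downs}\label{sec:rigid}

\begin{lemma}[The rank condition]\label{lem:rank}
Suppose that $\operatorname{rank}\ad v\ge2$ for all nonzero $v\in V_m\otimes\CC$. For any basis $(Z_i)$ of $V_1$, the operators $\ad Z_i$ on $V_m\oplus\cdots\oplus V_s$, with weights one, are of finite type.
\end{lemma}

\begin{proof}
Let $\nu\ne0$ and $[Z_i,v_j]=-\nu_iv_{j+1}$ for $m\le j\le s$, where $v_{s+1}=0$. On the span of the $v_j$, the operators $\ad Z_i$ are multiples of one operator. Hence $V_2\oplus\cdots\oplus V_s$ annihilates this span, and $\ad v_m$ has image in $\CC v_{m+1}$. So $v_m=0$, and then every $v_j$ vanishes.
\end{proof}

\begin{lemma}[Diagonal automorphisms]\label{lem:diagonal}
Suppose that $V_1$ has a basis $(e_i)$ of noncentral vectors in which every graded automorphism is diagonal. Then every bi-Lipschitz homeomorphism $\Phi$ of $H_\infty$ is affine.
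\end{lemma}

\begin{proof}
Write $f=\pi\Phi=\sum f_ie_i$, and let $x_i$ be the first-layer coordinates. Pansu's theorem gives $e_jf_i=0$ for $j\ne i$. By Lemma \ref{lem:mautner}, $f_i$ is a Lipschitz function of $x_i$ alone, and it is not constant. Since $\Phi$ preserves horizontal curves, the $V_2$-component $z$ of $\log\Phi$ satisfies $e_iz=\frac12f_i'[f,e_i]$. Taking commutators of vector fields gives, in distributions,
$$
 \bigl((\ad e_i)^ne_j\bigr)z=f_i^{(n)}(x_i)f_j'(x_j)[e_i,e_j]\qquad(n\ge1,\ j\ne i).
$$
The left side vanishes for $n\ge s$. Choosing $j$ with $[e_i,e_j]\ne0$, we see that $f_i$ is a polynomial. Being Lipschitz, it has degree one.
\end{proof}

\begin{lemma}[Small distortion]\label{lem:near}
Fix sub-Finsler Carnot metrics on $G_\infty$ and $H_\infty$, and suppose that the rank condition of Lemma \ref{lem:rank} holds for $m=1$. There is $\varepsilon_0>0$ such that every $(1+\varepsilon_0)$-bi-Lipschitz homeomorphism $G_\infty\to H_\infty$ is affine.
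\end{lemma}

\begin{proof}
Suppose that $\Phi_n$ are nonaffine and that their bi-Lipschitz constants tend to one. Use the setting of Section \ref{sec:lin} with $\fa=\gr\fh$, $E_j=V_{j+1}$, $Q_i=0$, $w_i=\kappa=1$, and $(X_i)$ a basis of the first layer of $G_\infty$. The derivative $\eta_i=X_i(\pi\Phi_n)$ exists almost everywhere on each $X_i$-line and is uniformly bounded. Let $\Omega_n$ be the corresponding excess. Then $0<\sup_{x,\,r>0}\Omega_n(x,r)/r<\infty$. After translations and conjugation by a dilation, we may assume that
$$
 \Phi_n(e)=e,\qquad h_n:=\Omega_n(e,1)>0,\qquad
 \Omega_n(y,\rho)\le2h_n\rho\quad(y\in\FF,\ \rho>0).
$$
A subsequence of $\Phi_n$ converges to a surjective isometry. Isometries of sub-Finsler Carnot groups are affine \cite{LDO}; let $L$ be the first-layer map of the limit. Then $h_n\to0$, and $\eta_i$ tends weakly to $\mu_i:=LX_i$ on $X_i$-lines. The family $(\ad\mu_i)$ is of finite type by Lemma \ref{lem:rank}.

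Steps 1--4 of the proof of Proposition \ref{prop:straighten} now apply with $r_n=1$ and $\beta=1$. Indeed, \eqref{eq:small} holds, and \eqref{eq:growth} holds for all $\rho>0$, so \eqref{eq:holder} holds without the term $1/r_n$. Equation \eqref{eq:displacement} holds almost everywhere on each $\sX_i$-line. The terms discarded in Step 3 by means of $r_n\to\infty$ are absent, because the bracket is graded and $\eta_i$ takes values in $E_0$. Only the second case of Step 4 occurs. We obtain the contradiction $h_n=o(h_n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The map $F$ of Lemma \ref{lem:smooth} is straight modulo $\fh$. Let $(X_i)$ project to a basis of $V_G$, and take $w_i=1$. For $m=1,\ldots,k$ in turn, we apply Proposition \ref{prop:straighten} with $\fa_j=\fh^{m+j}$ and $\kappa=m$.

For $m=1$ take $Q_i=0$. Hypothesis (i) holds because $\omega$ is bounded. Any sequence $(c_n,R_n)$ has a subsequence with an affine blow-down. The means $\mu_i$ exist along it and form a basis of $V_1$, so Lemma \ref{lem:rank} gives (ii). For $m\ge2$ no index is critical. The vectors $\pi Q_i$ form a basis of $V_1$ by Lemma \ref{lem:terminal}, and Lemma \ref{lem:rank} again gives (ii).

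We arrive at a map that is straight modulo the abelian ideal $\fh^{k+1}$. The corrections have changed $\pi F$ by a slow function, so Lemma \ref{lem:terminal} applies. The last assertion follows from Lemma \ref{lem:diagonal}, since $G_\infty\cong H_\infty$ and (R) excludes nonzero central vectors in $V_1$.
\end{proof}

\section{Filiform groups}\label{sec:fil}

By Vergne's classification \cite{Ver}, the graded algebra of a filiform algebra of step $s\ge3$ has a basis $X,Y_1\in V_1$, $Y_j\in V_j$ $(2\le j\le s)$ whose nonzero brackets are of one of two kinds:
\begin{align}
 &[X,Y_j]=Y_{j+1}\quad(j\le s-1);\label{eq:model}\\
 &[X,Y_j]=Y_{j+1}\quad(j\le s-2),\qquad[Y_j,Y_{s-j}]=(-1)^jY_s\qquad(s\ge5\text{ odd}).\label{eq:second}
\end{align}
The second kind will be covered by Theorem \ref{thm:B}. The first kind fails (R) and has nonaffine bi-Lipschitz maps.

Until the proof of Theorem \ref{thm:A}, assume that the cones are of the first kind. Lifting $X,Y_1$ and taking brackets gives bases of $\fg$ and of $\fh$, denoted by the same letters, in which
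$$
 [X,Y_j]=Y_{j+1},\qquad[Y_i,Y_j]\in\fk_{i+j+1},\qquad\fk_m:=\operatorname{span}\{Y_j:j\ge m\}.
$$
Let $x,y$ be the coordinates on the abelianization dual to $X,Y_1$, and put $K=\exp\fk_1\subseteq G$.

Xie \cite[Theorem 1.1]{Xie} proved that each quasiconformal homeomorphism of the group \eqref{eq:model} is a finite composition of left translations, graded automorphisms, and shears covering $(x,y)\mapsto(x,y+\varphi(x))$. Graded automorphisms preserve $\RR Y_1$. Every pointed blow-down therefore satisfies
\begin{equation}\label{eq:xie}
 \pi\Psi_\infty=(ax,\ by+\varphi(x)),\qquad ab\ne0,\quad\varphi(0)=0,
\end{equation}
where $a,b,\varphi$ may depend on the blow-down.

Take $F$ from Lemma \ref{lem:smooth}, write $F=\exp(\sum y_jY_j)\exp(uX)$, and let $\omega_j$ be the $Y_j$-component of $\omega$. Since $\fk_1$ is abelian modulo $\fk_4$,
\begin{equation}\label{eq:engel}
 dy_1=\omega_1,\qquad dy_2=u\omega_1+\omega_2,\qquad dy_3=\tfrac12u^2\omega_1+u\omega_2+\omega_3 .
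\end{equation}

\begin{lemma}[Oscillation on cosets]\label{lem:cosets}
For each $\varepsilon>0$ we have $|u(gz)-u(g)|\le C_\varepsilon\jb z^\varepsilon$ for all $g\in G$ and $z\in K$.
\end{lemma}

\begin{proof}
Fix $Y\in Y_1+\fk_2$ and put
$$
 \Theta(R):=\sup\{|u(ge^{tY})-u(g)|:g\in G,\ |t|\le R\}.
$$
Such vectors $Y$ span $\fk_1$. By \eqref{eq:chow}, applied to the free group on a basis of them, it suffices to show that $\Theta(R)=O(R^\varepsilon)$ for all $\varepsilon>0$. Equation \eqref{eq:xie} gives $\Theta(R)=o(R)$.

Suppose that $\beta_0:=\limsup\log(1+\Theta(R))/\log R$ is positive. If $\beta_0<1$, choose $0<\beta<\beta_0<\beta'<1$. If $\beta_0=1$, put $\beta=\frac34$ and $\beta'=1$. The supremum of $\Theta(R)/(R^\beta+R^{\beta'}/n)$ over $R\ge1$ is finite and tends to infinity with $n$. Let $R_n$ realize at least half of it, and put $h_n=\Theta(R_n)$. Then $R_n\to\infty$ and, for large $n$,
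\begin{equation}\label{eq:theta}
 R_n^\beta\le h_n=o(R_n),\qquad
 \Theta(\rho R_n)\le2h_n\max\{\rho^\beta,\rho^{\beta'}\}\quad(\rho\ge1/R_n).
\end{equation}
Choose $g_n$ such that $|u(g_ne^{tY})-u(g_n)|\ge h_n/2$ for some $|t|\le R_n$.

Let $\FF$ be free of step $s$ on $\sX,\sY$, with dual coordinates $\mathsf x,\mathsf y$ on its abelianization. Let $p_n:\FF\to G$ send $\sX$ to $h_nX$ and $\sY$ to $R_nY$. Consider the map $z\mapsto F(g_n)^{-1}F(g_np_n(z))$, and denote its coordinates $u$ and $y_3$ by $h_nv_n$ and $h_n^2R_n\psi_n$. The derivative $\sX v_n$ is bounded, and \eqref{eq:theta} controls $v_n$ along $\sY$-lines. By \eqref{eq:chow}, a subsequence converges locally uniformly to a uniformly continuous function $v$. On compact sets, \eqref{eq:engel} gives
$$
 \sX\psi_n=O(h_n/R_n),\qquad\sY\psi_n=\tfrac12v_n^2\,\omega_1(Y)+O(1/h_n).
$$
By \eqref{eq:xie}, we may assume that $\omega_1(Y)$ has mean $b\ne0$ along $Y$ at $(g_n,R_n)$. A subsequence of $\psi_n$ thus converges to a function $\psi$ with
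$$
 \sX\psi=0,\qquad\sY\psi=\tfrac12bv^2.
$$

Applying \eqref{eq:xie} at $(g_np_n(z),h_n)$ shows that $v$ is affine, with nonzero slope, on the $\sX$-line through any $z$. By \eqref{eq:guiv}, two $\sX$-lines diverge sublinearly in a left-invariant Riemannian metric. Since $v$ is coarsely Lipschitz for that metric, all the slopes equal one number $a\ne0$. Lemma \ref{lem:mautner}, applied to $v-a\mathsf x$, gives $v=a\mathsf x+f(\mathsf y)$. The function $f$ is nonconstant by the choice of $g_n$, and $|f(t)|\le2|t|^{\beta'}$ for $|t|\ge1$.

Put $\sU_0=[\sX,\sY]$ and $\sU_j=[\sY,\sU_{j-1}]$. These fields annihilate $v$. In distributions,
$$
 \sU_0\psi=abv,\qquad\sU_j\psi=abf^{(j)}(\mathsf y)\quad(j\ge1).
$$
Since $\sU_s=0$, the function $f$ is a polynomial. This is a contradiction if $\beta'<1$.

In the other case $\beta=\frac34$. In $\fg$ we have $[Y,[X,Y]]=\sum_{j\ge3}c_j(\ad X)^jY$ for some constants $c_j$. As $\psi_n$ factors through $p_n$,
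$$
 \sU_1\psi_n=\sum_{j\ge3}c_jR_nh_n^{1-j}\bigl((\ad\sX)^j\sY\bigr)\psi_n .
$$
The coefficients tend to zero by \eqref{eq:theta}. Hence $\sU_1\psi=0$ and $f'=0$, again a contradiction.
\end{proof}

\begin{lemma}[The transverse coordinate]\label{lem:transverse}
There is $a\ne0$ such that $u-ax$ is slow.
\end{lemma}

\begin{proof}
Let $R$ be large, $|t|\le R$ and $0<\varepsilon\le\frac12$. Let $\mathbb E$ denote integration over $K$ against the density $\phi_{R^2}$ of \eqref{eq:density}. On $K$, put $y_i^t(z)=y_i(ze^{tX})$ and $Y(t)=e^{t\ad X}Y_1=Y_1+tY_2+\cdots$. Then $Y(t)y_i^t(z)=(Y_1y_i)(ze^{tX})$.

On the support of $\phi_{R^2}$, Lemma \ref{lem:cosets} gives $u(ze^{tX})=u(e^{tX})+O(R^{2\varepsilon})=O(R)$. By \eqref{eq:engel},
\begin{equation}\label{eq:slice}
 Y(t)y_2^t=u(e^{tX})\,Y(t)y_1^t+O(R^{2\varepsilon}).
\end{equation}
For $i=1,2$, equations \eqref{eq:guiv} and \eqref{eq:engel} also give $y_i^t=O(R^{2i})$ and $y_i^t-y_i^0=O(R^i)$ there. Integrating by parts,
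$$
 \mathbb E[Y_jy_i^t]=O(R^{2i-2j}),\qquad
 \mathbb E[Y_jy_i^t]-\mathbb E[Y_jy_i^0]=O(R^{i-2j}).
$$
Consequently
$$
 \mathbb E[Y(t)y_1^t]=b_R+O(1/R),\qquad\mathbb E[Y(t)y_2^t]=c_R+c_R't+O(1),
$$
where $b_R=\mathbb E[Y_1y_1^0]$, $c_R$ and $c_R'$ do not depend on $t$.

By \eqref{eq:xie}, every sequence $R\to\infty$ has a subsequence along which $y_1^0=by+o(R^2)$ on the support, for some $b\ne0$. Along it $b_R\to b$. So $b_R$ stays away from zero. Averaging \eqref{eq:slice} now shows that $u(e^{tX})$ is within $O(R^{2\varepsilon})$ of an affine function of $t$ on $[-R,R]$. Comparing dyadic values of $R$, as in Step 5 above, we find $a$ such that $u(e^{tX})-at$ is slow. Lemma \ref{lem:cosets} extends this to $G$, and $a\ne0$ by \eqref{eq:xie}.
\end{proof}

The remaining coordinates are controlled by brackets that vanish in the cone. To detect these brackets we give one generator a large weight.

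\begin{proposition}[Lifting for cones of the first kind]\label{prop:first}
If $\fk_1\subseteq\fh$ is not abelian, then $\mathscr D_1(\Psi)=\{L\}$ with $L\in\mathscr L(G,H)$, and \eqref{eq:defect} holds.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:transverse}, $F_1:=F\exp(-(u-ax)X)$ is straight modulo $\fk_1$. It has the same coordinate $y_1$ as $F$. Suppose that $F_m$ is straight modulo $\fk_m$, that $\pi F_m-\pi\Psi$ is slow, and that $\fk_m$ is not abelian. We construct $F_{m+1}$ by Proposition \ref{prop:straighten}.

Take $\fa_j=\fk_{m+j}$, $e_j=Y_{m+j}$, $E_j=\RR e_j$ and $q=s-m$. Let $\kappa$ be the largest integer with $[\fa_j,\fa_k]\subseteq\fa_{j+k+\kappa}$ for all $j,k$. Then $2\le\kappa\le q$. For $j+k+\kappa\le q$, let $c_{j,k}$ be the coefficient of $e_{j+k+\kappa}$ in $[e_j,e_k]$. By maximality these numbers are not all zero. The Jacobi identity with $X$ gives
$$
 c_{j+1,k}=c_{j,k}-c_{j,k+1}\qquad(j+k+\kappa<q).
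$$
Hence some $c_{0,k}$ is nonzero, whereas $c_{0,0}=0$.

Use the generators $(X_1,X_2,X_3)=(X,Y_1,Y_m)$ of $\fg$, with weights $(1,1,\kappa)$. The homomorphism $\fg\to\fh/\fk_m$ defined by $F_m$ kills $Y_m$. We may thus take $Q_1\in aX+\fk_1$, $Q_2\in\fk_1$ and $Q_3=0$. Then \eqref{eq:filtration} and (i) hold, and only the index $3$ is critical.

We claim that the mean required in (ii) exists and equals $\mu e_0$ with $\mu\ne0$. For $m=1$ this follows from \eqref{eq:xie}, since $\eta_{3,0}=(Y_1y_1)e_0$. For $m\ge2$, Lemma \ref{lem:average} gives $\eta_{3,0}=A(Y_m)+Y_mf$ with $df$ slow. As $|e^{tY_m}|=O(1+|t|^{1/m})$, the function $Y_mf$ has mean zero at the sequences considered in (ii). The homomorphism $A:\fg\to\fh/\fh^{m+1}$ is onto by Lemma \ref{lem:terminal}, so $A(Y_m)\ne0$. This proves the claim.

The limiting operators are
$$
 T_1e_j=ae_{j+1},\qquad T_2=0,\qquad T_3e_j=\mu c_{0,j}e_{j+\kappa}.
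$$
Suppose that \eqref{eq:symbol} holds with $\nu\ne0$ and $v\ne0$. If $\nu_1=0$, then $v_j=0$ for $j<q$. It follows that $\nu_iv_q=0$ for all $i$, which is impossible. If $\nu_1\ne0$, then every $v_j$ is nonzero. The equation with $i=3$, $j=0$ gives $\nu_3=0$, because $c_{0,0}=0$. The other equations with $i=3$ then force all $c_{0,j}$ to vanish, which is also impossible. So (ii) holds, and we obtain $F_{m+1}$.

The process stops at an abelian ideal $\fk_m$ with $m\ge2$, and Lemma \ref{lem:terminal} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
If $G$ and $H$ are both Carnot, every graded isomorphism of their cones is induced by an isomorphism $G\to H$, and the theorem follows. This covers $s\le3$, since nilpotent Lie algebras of dimension at most four are Carnot.

Suppose that the cone is of the second kind. Condition (R) holds with $k=s-2$. Indeed, $\fh^{s-1}$ is abelian; the image of $\ad Y_j$ contains $Y_{j+1}$ and $Y_s$ for $j\le s-2$; and the image of $\ad(X+cY_1)$ contains $Y_2$ and $Y_3$. The lines $\RR X$ and $\RR Y_1$ are the centralizers in $V_1$ of $V_{s-1}$ and $V_2$, respectively. So graded automorphisms are diagonal, and Theorem \ref{thm:B} applies.

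Suppose that the cone is of the first kind. If $\fk_1\subseteq\fh$ is not abelian, use Proposition \ref{prop:first}. Otherwise $H$ is Carnot. In that case $\fk_1\subseteq\fg$ is abelian too, or else Proposition \ref{prop:first}, applied to a coarse inverse of $\Psi$, gives $G\cong H$. Either way $G$ is Carnot.
\end{proof}

\section{Isometric asymptotic cones with unbounded gaps}\label{sec:gap}

We return to lattices $N\subseteq G$ and $M\subseteq H$ with word metrics.

\begin{lemma}[The algebraic upper bound]\label{lem:upper}
One always has $\lQI\le\lalg$. If $H$ is Carnot, then $M$ has no multiplicative gap.
\end{lemma}

\begin{proof}
Let $A:G\to H$ be an isomorphism inducing $L$, and put $\lambda=\max\{\|L\|,\|L^{-1}\|\}$. The induced graded isomorphism $\widehat L$ is $\lambda$-bi-Lipschitz between the cones. Choose $\Psi(x)\in M$ at bounded distance from $A(x)$, for $x\in N$. This map is coarsely onto, and $\Psi(x)^{-1}\Psi(x')$ differs from $A(x^{-1}x')$ by bounded factors on either side.

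Suppose that $r_n=d_S(x_n,x_n')\to\infty$ and $\sigma_{r_n}(x_n^{-1}x_n')\to z$. Then $\sigma_{r_n}(\Psi(x_n)^{-1}\Psi(x_n'))\to\widehat L(z)$. By \cite{Pan83}, the ratio $d_T(\Psi x_n,\Psi x_n')/r_n$ has a limit in $[\lambda^{-1},\lambda]$. Hence $\Psi$ is a $(\lambda+\varepsilon,A_\varepsilon)$-quasi-isometry for every $\varepsilon>0$.

If two word metrics on $M$ have isometric cones, a Pansu differential of the isometry is a graded automorphism whose first layer is an isometry of the limit norms. When $H$ is Carnot, this first layer lies in $\mathscr L(H,H)$. Then $\lalg=1$, and so $\lQI=1$.
\end{proof}

Since $d_{S_k}=\lceil d_S/k\rceil$, we have $\ell_{S_k}=\ell_S/k$. The Carnot dilation by $k$ is therefore an isometry from the cone of $d_S$ to that of $d_{S_k}$. The next lemma uses the standard relation between scalar automorphisms and Carnot gradings; compare \cite{Cor16}.

\begin{lemma}[Powers of a generating set]\label{lem:powers}
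If $H$ is not Carnot, then $\lalg(d_S,d_{S_k})\to\infty$ for every finite symmetric generating set $S$ of $M$.
\end{lemma}

\begin{proof}
Put $\mathscr L=\mathscr L(H,H)$. If an automorphism of $\fh$ induced $tI$ on $V_H$, with $t>0$ and $t\ne1$, its generalized eigenspaces for $t,t^2,\ldots,t^s$ would form a Carnot grading. So the homomorphism
$$
 \RR_{>0}\times\mathscr L\longrightarrow\operatorname{GL}(V_H),\qquad(t,L)\longmapsto tL,
$$
is injective. Both $\mathscr L$ and the image are semialgebraic subgroups, hence closed. By the open mapping theorem, the homomorphism is proper. If $\lalg(d_S,d_{S_k})$ were bounded along a subsequence, there would be $L_k\in\mathscr L$ with $k^{-1}L_k$ in a compact subset of $\operatorname{GL}(V_H)$. This contradicts properness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $\Psi$ be a $(\Lambda,A)$-quasi-isometry and $L\in\mathscr D_1(\Psi)$, so that $\|L^{\pm1}\|\le\Lambda$. In case (1), Theorems \ref{thm:A} and \ref{thm:B} give $L\in\mathscr L(G,H)$, and hence $\lalg\le\Lambda$. In case (2), Lemma \ref{lem:near} and Theorem \ref{thm:B} give the same inequality whenever $\Lambda\le1+\varepsilon_0$. With Lemma \ref{lem:upper}, this proves (1) and (2).

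If $H$ is filiform or satisfies (R), assertion (3) follows from (1), (2) and Lemmas \ref{lem:upper} and \ref{lem:powers}. Let $H$ be metabelian with $\dim V_1\le2$. Abelian groups are Carnot, so assume $s\ge2$. If (R) fails for $k=1$, there is a nonzero $v\in V_1\otimes\CC$ with $\operatorname{rank}\ad v\le1$. The image of $\ad v$ is then $V_2\otimes\CC$, so $v$ centralizes all higher layers. Completing $v$ to a basis $v,X$, we get $V_{j+1}\otimes\CC=[X,V_j\otimes\CC]$ for $j\ge2$. Thus $V_2,\ldots,V_s$ are lines, and $H$ is filiform.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
Let $\fh$ be the five-dimensional filiform algebra with nonzero brackets
$$
 [X,Y_1]=Y_2,\qquad[X,Y_2]=Y_3,\qquad[X,Y_3]=Y_4,\qquad[Y_1,Y_2]=Y_4.
$$
The structure constants are rational and $X,Y_1$ generate $\fh$. By Malcev's theorem, $S=\{e^{\pm X},e^{\pm Y_1}\}$ generates a lattice. The norm $\ell_S$ is the $\ell^1$ norm in the basis $X,Y_1$.

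An automorphism induces on $V_H$ a map $L$ with $LX=aX+cY_1$ and $LY_1=bY_1$. It multiplies $[X,Y_3]$ by $a^3b$ and $[Y_1,Y_2]$ by $ab^2$, so $b=a^2$. Regard $L$ as a map from $\ell_S$ to $\ell_S/k$, and put $\lambda=\max\{\|L\|,\|L^{-1}\|\}$. The eigenvalues of $L$ give $\lambda\ge a^2/k$ and $\lambda\ge k/|a|$. Therefore
$$
 \lambda^3\ge\frac{a^2}k\cdot\frac{k^2}{a^2}=k.
$$
Conversely, $X\mapsto aX$, $Y_j\mapsto a^{j+1}Y_j$ is an automorphism for every $a\ne0$, and $a=k^{2/3}$ gives $\lambda=k^{1/3}$. By Theorem \ref{thm:C}(1), $\lQI(d_S,d_{S_k})=k^{1/3}$.

In dimension at most four every nilpotent Lie algebra is Carnot, so Lemma \ref{lem:upper} excludes a gap.
\end{proof}

\appendix
\section{}\label{app}

\subsection{Smoothing}
\begin{proof}[Proof of Lemma \ref{lem:smooth}]
We use the group barycenter, as in \cite{BK}. Given points $h_i\in H$ and weights $\rho_i$ of sum one, the equation $\sum\rho_i\log(h^{-1}h_i)=0$ has a unique solution $h$, which is polynomial in the data. This follows by induction on the step: multiplying $h$ by a central element $e^Z$ subtracts $Z$ from the sum. The solution is equivariant under left translations.

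Choose a separated net $(x_i)$ in $G$ and a smooth partition of unity $(\rho_i)$ with uniformly bounded differentials, supported in balls of a fixed radius about the $x_i$. Let $F(x)$ be the barycenter of the points $\Psi(x_i)$ with weights $\rho_i(x)$. Near any $x_0$, boundedly many indices occur, and after left translation by $\Psi(x_0)^{-1}$ the data lie in a fixed compact set. Both bounds follow.
\end{proof}

\subsection{Systems of finite type}
\begin{proof}[Proof of Lemma \ref{lem:poly}]
Let $\mathcal M$ be the left module over the enveloping algebra of $\ff\otimes\CC$ with one generator for each scalar component of $\xi$, and with the given equations as relations. It is graded if the components of $\xi_j$ have degree $-j$ and $\sX_i$ has degree $w_i$. We show that $\dim\mathcal M<\infty$.

The quotient $\mathcal M/\ff^2\mathcal M$ is a finitely generated module over $\CC[\sX_1,\ldots,\sX_d]$. Its fiber at $\nu$ is dual to the solution space of \eqref{eq:symbol}. It is therefore supported at the origin, and is finite dimensional by the Nullstellensatz.

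Choose graded ideals $\ff^2=\mathfrak i_0\supset\mathfrak i_1\supset\cdots\supset0$ with $\mathfrak i_k=\RR Z_k\oplus\mathfrak i_{k+1}$, where $Z_k$ is homogeneous and central modulo $\mathfrak i_{k+1}$. Put $\mathcal M_k=\mathcal M/\mathfrak i_k\mathcal M$. Suppose that $\mathcal M_k=\mathcal M_{k+1}/Z_k\mathcal M_{k+1}$ is finite dimensional. By the graded Nakayama lemma, $\mathcal M_{k+1}$ is finitely generated over $\CC[Z_k]$. Thus $\mathcal M_{k+1}/(Z_k-1)\mathcal M_{k+1}$ is a finite-dimensional $\ff$-module. On it $Z_k$ acts as the identity, and has trace zero because $Z_k\in\ff^2$. So this quotient vanishes. Hence $\mathcal M_{k+1}$ is a torsion $\CC[Z_k]$-module, and is finite dimensional. By induction, $\dim\mathcal M<\infty$.

Since $\mathcal M$ is graded, every sufficiently long product of elements of $\ff$ annihilates it, and therefore annihilates $\xi$. In particular a power of a left-invariant Laplacian does so, and $\xi$ is smooth by elliptic regularity. Taylor's formula along the lines $t\mapsto\exp(tZ)$ shows that $\xi\circ\exp$ is a polynomial.
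\end{proof}

\subsection{Invariant directions}
\begin{proof}[Proof of Lemma \ref{lem:mautner}]
The function $\varrho(g)=\sup_z|f(zg)-f(z)|$ is symmetric, subadditive and continuous. Its zero set is a closed subgroup, with Lie algebra $\mathfrak s=\{Z:Zf=0\}$. After dividing by the largest ideal contained in $\mathfrak s$, we must show that $\mathfrak s=0$.

Otherwise choose $0\ne Z\in\mathfrak s$ as deep as possible in the lower central series. It is not central, and $\ad Z$ is nilpotent, so there is $W$ with $[Z,W]\ne0=[Z,[Z,W]]$. For every $t$,
$$
 \varrho\bigl(\exp(W/n+t[Z,W])\bigr)=\varrho\bigl(e^{ntZ}e^{W/n}e^{-ntZ}\bigr)=\varrho(e^{W/n})\longrightarrow0.
$$
Hence $[Z,W]\in\mathfrak s$, contrary to the choice of $Z$.
\end{proof}

\begin{thebibliography}{MST26}

\bibitem[AL87]{AL} M. Avellaneda and F.-H. Lin, \emph{Compactness methods in the theory of homogenization}, Comm. Pure Appl. Math. 40 (1987), 803--847.

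\bibitem[AY25]{AY} G. Antonelli and R. Young, \emph{Ergodic maps and the cohomology of nilpotent Lie groups}, Math. Ann. 392 (2025), 5491--5519.

\bibitem[BK81]{BK} P. Buser and H. Karcher, \emph{Gromov's almost flat manifolds}, Ast\'erisque 81 (1981).

\bibitem[BLD13]{BLD} E. Breuillard and E. Le Donne, \emph{On the rate of convergence to the asymptotic cone for nilpotent groups and subFinsler geometry}, Proc. Natl. Acad. Sci. USA 110 (2013), 19220--19226.

\bibitem[Bur26]{Bur} D. Burago, \emph{Quasi-isometric lattices that are not bi-Lipschitz equivalent}, arXiv:2611.39122.

\bibitem[Cor16]{Cor16} Y. Cornulier, \emph{Gradings on Lie algebras, systolic growth, and cohopfian properties of nilpotent groups}, Bull. Soc. Math. France 144 (2016), 693--744.

\bibitem[Cor18]{Cor18} Y. Cornulier, \emph{On the quasi-isometric classification of locally compact groups}, in New directions in locally compact groups, London Math. Soc. Lecture Note Ser. 447, 2018.

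\bibitem[Das26]{Das} K. Das, \emph{Integrable measure equivalence and Gromov's conjecture on nilpotent groups}, arXiv:2611.12009.

\bibitem[DLT25]{DLT} T. Delabie, C. Llosa Isenrich and R. Tessera, \emph{$L^p$ measure equivalence of nilpotent groups}, arXiv:2505.17865.

\bibitem[DR10]{DR} B. Doubrov and O. Radko, \emph{Graded nilpotent Lie algebras of infinite type}, J. Lie Theory 20 (2010), 525--541.

\bibitem[GK21]{GK} T. Gotfredsen and D. Kyed, \emph{Cohomological induction and uniform measure equivalence}, Fund. Math. 255 (2021), 19--49.

\bibitem[GLP23]{GLP} J. Garc\'ia-Mej\'ia, C. Llosa Isenrich and G. Pallier, \emph{On the Dehn functions of central products of nilpotent groups}, arXiv:2310.11144.

\bibitem[Gui73]{Gui} Y. Guivarc'h, \emph{Croissance polynomiale et p\'eriodes des fonctions harmoniques}, Bull. Soc. Math. France 101 (1973), 333--379.

\bibitem[HS90]{HS} W. Hebisch and A. Sikora, \emph{A smooth subadditive homogeneous norm on a homogeneous group}, Studia Math. 96 (1990), 231--236.

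\bibitem[LDO16]{LDO} E. Le Donne and A. Ottazzi, \emph{Isometries of Carnot groups and sub-Finsler homogeneous manifolds}, J. Geom. Anal. 26 (2016), 330--345.

\bibitem[LPT20]{LPT} C. Llosa Isenrich, G. Pallier and R. Tessera, \emph{Cone-equivalent nilpotent groups with different Dehn functions}, arXiv:2008.01211.

\bibitem[MST26]{MST} M. Mukherjee, S. Samanta and S. Thandar, \emph{Cohomology and multiplicative gaps for quasi-isometries of nilpotent groups}, arXiv:2610.13055.

\bibitem[OW10]{OW} A. Ottazzi and B. Warhurst, \emph{Contact and 1-quasiconformal maps on Carnot groups}, arXiv:1001.3817.

\bibitem[Pan83]{Pan83} P. Pansu, \emph{Croissance des boules et des g\'eod\'esiques ferm\'ees dans les nilvari\'et\'es}, Ergodic Theory Dynam. Systems 3 (1983), 415--445.

\bibitem[Pan89]{Pan89} P. Pansu, \emph{M\'etriques de Carnot--Carath\'eodory et quasiisom\'etries des espaces sym\'etriques de rang un}, Ann. of Math. (2) 129 (1989), 1--60.

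\bibitem[Sau06]{Sau} R. Sauer, \emph{Homological invariants and quasi-isometry}, Geom. Funct. Anal. 16 (2006), 476--515.

\bibitem[Sha04]{Sha} Y. Shalom, \emph{Harmonic analysis, cohomology, and the large-scale geometry of amenable groups}, Acta Math. 192 (2004), 119--185.

\bibitem[Sim97]{Sim} L. Simon, \emph{Schauder estimates by scaling}, Calc. Var. Partial Differential Equations 5 (1997), 391--407.

\bibitem[Ver70]{Ver} M. Vergne, \emph{Cohomologie des alg\`ebres de Lie nilpotentes. Application \`a l'\'etude de la vari\'et\'e des alg\`ebres de Lie nilpotentes}, Bull. Soc. Math. France 98 (1970), 81--116.

\bibitem[Xie13]{Xie} X. Xie, \emph{Quasiconformal maps on model filiform groups}, arXiv:1308.3027.

\end{thebibliography}

\end{document}
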